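\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\1}{\mathbf 1}
\newcommand{\RR}{\mathbf R}
\newcommand{\BB}{\mathbf B}
\newcommand{\SSS}{\mathbf S}
\newcommand{\mO}{\mathbf{mO}}
\newcommand{\MO}{\mathbf{MO}}
\newcommand{\bO}{\mathbf{bO}}
\newcommand{\g}{\mathfrak g}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\fX}{\mathfrak X}
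\newcommand{\sD}{\mathsf D}
\newcommand{\sM}{\mathsf M}
\newcommand{\Th}{\mathrm M}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\OrbSp}{\mathrm{OrbSp}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

\begin{document}

\title{Bordism and duality for orbispectra\\ with compact Lie isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Pardon constructed a duality involution on finite orbispectra and used it to identify derived orbifold bordism with the homology theories of global Thom spectra.
His arguments require finite isotropy groups, since they rely on the existence of enough vector bundles.
We prove both theorems for arbitrary compact Lie isotropy groups.
The involution is characterized by a universal property, and on compact smooth stacks it is given by Atiyah's formula with the tangent complex.
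The Pontryagin--Thom isomorphism is an equivalence of spectra, valid for every tangential structure.
Its cycles are compact derived stacks, which are not assumed to have global charts.
\end{abstract}

\section{Introduction}

The Pontryagin--Thom construction turns bordism of manifolds into stable homotopy theory.
Versions for a fixed compact Lie group go back to \cite{wasserman,tomdieck,brockerhook}; see \cite[\S6.2]{schwede} for a recent account.
Pardon \cite{pardon} proved a version in which no group is fixed.
He constructed a category of finite orbispectra with a duality involution $D$, and showed that for a global Thom spectrum $E$ the groups $E^{-*}(DX)$ are bordism groups of derived orbifolds over $X$.
All isotropy groups in that work are finite.
The category, the involution and the isomorphism each rest on the existence of enough vector bundles \cite{enough}, which fails for compact Lie isotropy \cite{luckoliver}.
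Pardon also leaves open whether $D$ has a universal property.

We prove the duality and Pontryagin--Thom theorems for arbitrary compact Lie isotropy, and we find a universal property for $D$.
An example shows why a different method is needed.

\begin{example}
Let $X$ be the mapping torus of the automorphism of $\BB T^2$ given by $\bigl(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\bigr)$.
It is a closed smooth stack of dimension $-1$.
The weights of a vector bundle on $X$ form a finite set preserved by this matrix, so they are all zero.
Thus no nontrivial representation of $T^2$ can be used to stabilize over $X$.

Now attach a $2$-cell with trivial isotropy along a section of $X\to S^1$.
The resulting finite complex is not homotopy equivalent to any smooth stack.
Indeed, in a smooth model the normal bundle of the locus with isotropy $T^2$ would give a vector bundle on $X$, so it would vanish, and this locus would be everything.
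One therefore cannot define $D$ by thickening complexes to smooth stacks, as is done in \cite{pardon}.
\end{example}

\subsection{Categories of orbispectra}

We work with $\infty$-categories, and write $\hom$ for mapping spectra.
Let $\Orb$ be the category of stacks $\BB G$, for $G$ compact Lie, with spaces of maps induced by injective homomorphisms.
An \emph{orbispace} is a presheaf on $\Orb$ \cite{gepnerhenriques}; thus maps of orbispaces are by definition representable.
Orbispaces over $\BB G$ are the same as $G$-spaces.
The terminal orbispace $\N$ is Rezk's normal subgroup classifier \cite{rezk}, and its part with finite isotropy is the orbispace $R(*)$ of \cite{pardon}.

Following Cnossen \cite{cnossen}, we put
\[
\Sp(X):=\lim_{\BB G\to X}\Sp_G,\qquad\OrbSp:=\Sp(\N),
\]
where $\Sp_G$ is the category of genuine $G$-spectra.
See also \cite{lnp,konovalovprikhodko}.
A pair $(X,A)$ with a virtual vector bundle $\xi$ has a Thom spectrum $(X,A)^\xi\in\OrbSp$.
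The \emph{finite} orbispectra are those built from the objects $\BB G^\xi$ by shifts and cofibers.

We write $\wedge$ for the smash product of $\Sp(X)$, with unit $\1$.
We write $X\times Y$ for the product of orbispaces which extends $\BB H\times\BB G=\BB(H\times G)$; the categorical product is $X\times_\N Y$.
There is an external product $\boxtimes:\Sp(X)\times\Sp(Y)\to\Sp(X\times Y)$, and a diagonal $\Delta:X\to X\times X$.

\subsection{Duality}

For $F\in\OrbSp$, define $DF\in\OrbSp$ by the universal property
\begin{equation}\label{Ddef}
\hom(F',DF)\simeq\hom_{\Sp(\N\times\N)}(F'\boxtimes F,\Delta_!\1).
\end{equation}
This is modelled on Costenoble--Waner duality for parametrized spectra \cite[Chapter 18]{maysigurdsson}; compare \cite{klein,cnossen}.
A \emph{smooth stack} is a separated stack which is locally the quotient of a manifold by a compact Lie group.
Its tangent complex has an invertible Thom spectrum $S^{TX}\in\Sp(X)$, which is $S^{TU-\g}$ over a chart $U/G$.

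\begin{theorem}\label{duality}\leavevmode
\begin{enumerate}
\item The functor $D$ restricts to an exact contravariant involution of finite orbispectra, and $D(\BB G^\xi)\simeq\BB G^{\g-\xi}$.
\item There is a colimit preserving functor $\int:\OrbSp\to\Sp$ with natural equivalences $\hom(DF,E)\simeq\int F\wedge E$ for $F$ finite and $E$ arbitrary.
\item Let $X$ be a compact smooth stack with collared boundary, let $A\subseteq\partial X$ be a compact codimension zero substack with boundary, and let $\xi$ be a vector bundle on $X$. Then
\[
D\bigl((X,A)^{-\xi}\bigr)\simeq(X,\partial X-A^\circ)^{\xi-TX},
\]
and the dual of a codimension zero inclusion is the collapse map.
\end{enumerate}
\end{theorem}

We define the $E$-homology of any orbispectrum $F$ by $E_*(F):=\pi_*\int F\wedge E$.
For finite $F$ this is $E^{-*}(DF)$, as in \cite{pardon}.

\subsection{Geometric bordism theories}

A \emph{derived stack} is a separated stack which is locally the derived zero locus of a section of a vector bundle on a smooth stack.
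Let $K$ be the orbispace classifying virtual vector bundles.
A \emph{tangential structure} is any map of orbispaces $\beta:B\to K$.
Let $\Omega_k(B)$ be the set of compact derived stacks $Z$ with a lift of $[TZ]-[\RR^k]$ to $B$, modulo bordism.
A bordism is a derived stack proper over $\RR$, with such a lift for its relative tangent complex; its ends are the fibers over $0$ and $1$.
These sets are the homotopy groups of a spectrum $\Bord(B)$.

Three examples are the zero map $\N\to K$, the orbispace $\bO$ of coarsely stable bundles $V-\RR^{|V|}$, and the orbispace $K_0$ of all virtual bundles of rank zero.
Given one of these and a vector bundle $\xi$ on $X$, the structure $\xi+\beta$ on $X\times_\N B$ defines groups
\[
\Omega_*^{\mathrm{fr}}(X^{-\xi}),\qquad\Omega_*^{\mathrm{cst}}(X^{-\xi}),\qquad\Omega_*^{\mathrm{der}}(X^{-\xi}),
\]
respectively.
For pairs we take the cofiber of the map of bordism spectra.
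For example, $\Omega_*^{\mathrm{der}}(X)$ is bordism of compact derived stacks with a representable map to $X$, and $\Omega_*^{\mathrm{der}}(\N)$ is bordism of all compact derived stacks.

\subsection{Pontryagin--Thom isomorphism}

Let $\Th B\in\OrbSp$ be the Thom spectrum of $-\beta$.

\begin{theorem}\label{pt}
There is a natural equivalence of spectra $\Bord(B)\simeq\int\Th B$ for every tangential structure $B\to K$.
In particular, for Schwede's global Thom spectra there are natural isomorphisms
\[
\SSS_*\cong\Omega_*^{\mathrm{fr}},\qquad\mO_*\cong\Omega_*^{\mathrm{cst}},\qquad\MO_*\cong\Omega_*^{\mathrm{der}}
\]
on all $(X,A)^{-\xi}$, where $(X,A)$ is any orbispace pair and $\xi$ is a vector bundle on $X$.
\end{theorem}

Together with Theorem \ref{duality}(2), this describes stable maps.

\begin{corollary}\label{maps}
Let $X$ and $Y$ be finite orbispaces with vector bundles $\xi$ and $\zeta$.
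Homotopy classes of maps $D(X^{-\xi})\to Y^{-\zeta}$ correspond to bordism classes of compact derived stacks $Z$ with representable maps to $X$ and to $Y$ and a path $[TZ]\simeq[\xi]+[\zeta]$.
\end{corollary}

For finite isotropy, these statements take the form of Theorems \ref{duality}, \ref{pt} and Corollary \ref{maps}'s counterparts in \cite{pardon}.
The homology groups agree with those defined there: a compact orbifold is a global quotient by \cite{enough}, and both definitions then give the equivariant cohomology of the Thom spectrum in Theorem \ref{duality}(3).
We neither construct nor use a functor between the two categories of orbispectra.

For finite isotropy, Pardon further uses Wasserman's transversality theorem to identify $\Omega_*^{\mathrm{cst}}$ with bordism of smooth orbifolds.
This last step has no general analogue.
The equivariant Pontryagin--Thom map is known to fail to be an isomorphism for some groups \cite[\S6.2]{schwede}, and no other isomorphism exists either.

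\begin{proposition}\label{smoothfails}
If the identity component of $G$ is not central, then bordism of smooth stacks and $\mO_*$ are not isomorphic as homology theories on pairs over $\BB G$.
\end{proposition}

We do not prove a converse.
For a fixed product of a finite group and a torus, see \cite[Theorem 6.2.33]{schwede}; a stably complex version for groups with central identity component has been announced by Brink (see \cite{groenjes}).

For trivial isotropy, derived bordism was computed by Spivak \cite{spivak}.
Blakey and Keenan \cite{blakeykeenan} give a homotopy coherent Pontryagin--Thom theorem in that case, and raise the extension to orbifolds as a further problem.
Our proof of Theorem \ref{pt} uses the sheaf-theoretic methods of \cite{madsenweiss,gmtw} and has two steps.
We first show that bordism is assembled from its values over the stacks $\BB G$.
For this we embed only the \emph{coarse space} of a cycle in Euclidean space, which requires no vector bundles.
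We then describe $D(\BB G)$ as a moduli space of framed cycles.
Fiber product with these cycles gives a Pontryagin--Thom map which is coherently natural in $\BB G$.

\section{Duality for finite orbispectra}

\subsection{Change of groups}

The categories $\Sp_G$ form a diagram of presentably symmetric monoidal categories under restriction along all homomorphisms \cite{lnp}.
For a map of orbispaces $f$, the functor $f^*$ has a left adjoint $f_!$ which satisfies base change and the projection formula \cite{cnossen}, \cite[Theorem A]{konovalovprikhodko}.
The product $\boxtimes$ is given over $\BB H\times\BB G$ by inflating to $H\times G$ and smashing, and it commutes with $f_!$ in each variable.
The objects $\BB G^\xi$ are compact generators of $\OrbSp$.

A point $\BB J\to X\times Y$ consists of closed normal subgroups $N_1,N_2\subseteq J$ with trivial intersection, and points $\BB(J/N_1)\to X$ and $\BB(J/N_2)\to Y$.
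Hence $\Delta:\N\to\N\times\N$ is the inclusion of the locus $N_1=N_2=1$, where the isotropy injects into both factors.

We use the Wirthm\"uller isomorphism \cite[II.6]{lms} in the following form.
Let $f:\BB J\to\BB H$ be induced by a subgroup, let $L$ be the tangent representation of $H/J$, and let $t:\1\to f_!S^{-L}$ be the collapse map of an embedding of $H/J$ in a representation.
Then
\begin{equation}\label{wirth}
\hom(f^*F,S^L\wedge F')\to\hom(F,f_!F'),\qquad u\mapsto f_!(S^{-L}\wedge u)\circ(t\wedge F),
\end{equation}
is an equivalence.

\begin{lemma}\label{fixed}
Let $p_*:\Sp(X\times\BB G)\to\Sp(X)$ be the right adjoint of $p^*:=-\boxtimes\1$.
Then $p_*$ preserves colimits and satisfies the projection formula.
For every $f:X\to X'$, the natural map $f_!p_*\to p_*(f\times1)_!$ is an equivalence.
\end{lemma}

\begin{proof}
Since $p^*$ commutes with $f_!$, its right adjoint commutes with $f^*$.
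So over each $\BB H\to X$, the functor $p_*$ is the $G$-fixed point functor $\Sp_{H\times G}\to\Sp_H$.
This preserves colimits, and it satisfies the projection formula because $\Sp_H$ is generated by dualizable objects.

For the last assertion, base change reduces us to $X'=\BB H$.
The functor $f_!$ is the colimit of $(fx)_!x^*$ over all $x:\BB J\to X$, so we may also take $X=\BB J$.
We must show that $\hom(F,f_!p_*E)\to\hom(p^*F,(f\times1)_!E)$ is an equivalence.
Apply \eqref{wirth} to $J\subseteq H$ and to $J\times G\subseteq H\times G$.
The second collapse map is the inflation of the first, so our map becomes the adjunction equivalence
$\hom(f^*F,S^L\wedge p_*E)\simeq\hom(p^*f^*F,S^L\wedge E)$.
\end{proof}

\subsection{The involution}

\begin{proof}[Proof of Theorem \ref{duality}(1) and (2)]
The right side of \eqref{Ddef} takes colimits in $F'$ to limits, so $DF$ exists, and $D$ is exact.

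Let $\delta:\BB G\to\BB G\times\BB G$ be the diagonal.
Its tangent representation is $\g$, so \eqref{wirth} gives
\[
\hom(F'\boxtimes F,\delta_!\1)\simeq\hom(F'\wedge F,S^\g)\qquad(F,F'\in\Sp_G).
\]
Thus the collapse map of $\delta$ gives a pairing
\begin{equation}\label{theta}
\theta_\xi:S^{\g-\xi}\boxtimes S^\xi\to\delta_!\1
\end{equation}
which is universal in each of its two variables.

Let $i:\BB G\to\N$ and $E\in\OrbSp$.
The pullback of $\Delta$ along $1\times i$ is $(i\times1)\circ\delta$, so
$(1\times i)^*\Delta_!E\simeq p^*E\wedge(i\times1)_!\delta_!\1$.
Put $P:=\delta_!\1\wedge(\1\boxtimes S^{-\xi})$.
The functor $F'\mapsto\hom(F'\boxtimes\BB G^\xi,\Delta_!E)$ is therefore represented by
\begin{equation}\label{compute}
p_*\bigl(p^*E\wedge(i\times1)_!P\bigr)\simeq E\wedge i_!p_*P\simeq E\wedge\BB G^{\g-\xi}.
\end{equation}
The first equivalence is Lemma \ref{fixed}, and the second is the universality of $\theta_\xi$.
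For $E=\1$, this says that the image $\BB G^{\g-\xi}\boxtimes\BB G^\xi\to\Delta_!\1$ of $\theta_\xi$ is universal in its first variable.
Exchanging the factors, the same argument shows that it is universal in its second variable.
Hence the natural map $F\to DDF$, which comes from the symmetry of \eqref{Ddef}, is an equivalence for $F=\BB G^\xi$.
By exactness, $D$ preserves finite objects and is an involution on them.

Smashing the universal pairing with $E\boxtimes\1$ gives a natural map
\[
\hom(F',E\wedge DF)\to\hom(F'\boxtimes F,\Delta_!E).
\]
By \eqref{compute} it is an equivalence for finite $F$.
Its target is symmetric in $F$ and $F'$.
Write $E(F):=\hom(DF,E)$ for finite $F$, and extend to all $F$ by filtered colimits; the result preserves colimits in both variables.
Substituting $DF$ and $DF'$ in the symmetry just found gives $(E\wedge F)(F')\simeq(E\wedge F')(F)$, first for finite $F,F'$ and then for all.
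Define $\int E:=E(\1)$ and take $F'=\1$.
\end{proof}

\section{Derived stacks}

\subsection{Local structure}

We use the following facts about derived smooth manifolds \cite{spivak,steffens,blx}.
They form a category with finite limits and open descent, and the inclusion of manifolds preserves transverse fiber products.
If $s$ is a section of a vector bundle $\tau\to U$, its derived zero locus $Z(s)$ has the Koszul complex of $s$ as its structure sheaf, and has tangent complex $[TU\to\tau]$.
A map inducing an equivalence on tangent complexes is a local isomorphism.

A derived stack $Z$ is a sheaf on derived manifolds which has a second countable Hausdorff coarse space $|Z|$ and is covered by open substacks $Z(s)/G$, with $G$ compact Lie and $s$ equivariant.
It is smooth if we can take $\tau=0$.
A map is \emph{representable} if it is injective on isotropy groups, and \emph{proper} if it is proper on coarse spaces.
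By the slice theorem, a point $z$ with isotropy $H$ has a \emph{slice chart} $Z(s)/H$, in which $U$ is open in a representation and $z=0$.
Invariant polynomials embed $|Z|$ locally in Euclidean space, and invariant cutoff functions give partitions of unity.
In particular, equivalences of sheaves on $|Z|$ are detected on stalks \cite[\S7.2]{htt}.

Throughout, $\Lambda$ denotes a manifold of parameters.

\begin{lemma}\label{local}
Let $Z=Z(s)/H$ be a slice chart, and let $G$ be compact or equal to $\GL_n(\RR)$.
\begin{enumerate}
\item The sheaf of sections of a vector bundle on $Z\times\Lambda$ has no cohomology in positive degrees, and sections along $\BB H\times\Lambda$ extend locally.
\item Near each point of $\BB H\times\Lambda$, a principal $G$-bundle on $Z\times\Lambda$ is isomorphic to the pullback of its restriction to $\BB H\times\Lambda$, by an isomorphism extending the identity.
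\item A map from $Z$ to a smooth stack extends to $U/H$ near $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Without the group, (1) holds because the Koszul complex consists of fine sheaves in nonpositive degrees.
Integration over $H$ makes the invariant sections a natural retract of all sections, which gives (1) in general.
In the same way, invariant functions on $Z(s)$ with values in a representation extend to $U$.

In (2), the isomorphisms form a bundle with fiber $G$.
A faithful representation of $G$ embeds it in a vector bundle as a fiberwise neighborhood retract, so (1) applies.
In (3), we may take the target to be an open subset of a representation modulo $G$.
By (2) the $G$-bundle comes from a homomorphism $H\to G$, and what remains is an invariant function, which extends.
\end{proof}

By (3), a fiber product of derived stacks over a smooth stack is again a derived stack.
Locally it is cut out in $(U_1\times U_2\times G)/(H_1\times H_2)$ by $s_1$, $s_2$ and the difference of the two maps to the target representation.

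\subsection{Maps to orbispaces}

The \emph{concordance space} of a presheaf $\F$ on manifolds is $\|\F\|:=\colim_{[n]\in\mathbf\Delta^{\mathrm{op}}}\F(\mathbf A^n)$, where $\mathbf A^n$ is the affine span of the standard simplex.
This construction preserves colimits, and it inverts sheafification and smooth homotopy equivalences.
For a pointed sheaf,
\begin{equation}\label{bbp}
\pi_k\|\F\|=\frac{\{\text{compactly supported sections over }\RR^k\}}{\text{compactly supported concordance}}.
\end{equation}
These statements are proved or recalled in \cite[\S1 and \S2.2]{bbp}.

Let $\sD$ be the category of derived stacks and representable maps, with the topology of open covers.
A presheaf $\F$ on its smooth objects has an underlying orbispace $\Pi\F(\BB H):=\|\F(\BB H\times-)\|$.
On smooth stacks, $\Pi$ preserves products and the colimits given by open covers, and $\Pi(U/G)$ is the $G$-space $U$; see \cite{ccl}.
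We often omit $\Pi$.

\begin{lemma}\label{stalk}
Let $z\in Z$ have isotropy $H$, and let $G$ be as in Lemma \ref{local}.
Then restriction gives an equivalence
\[
\colim_{O\ni z}\|\Map(O\times-,\BB G)\|\to\|\Map(\BB H\times-,\BB G)\|,
\]
where $O$ runs over open neighborhoods.
The same holds for representable maps.
\end{lemma}

\begin{proof}
Let $\F(\Lambda)$ consist of germs of $G$-bundles along $\BB H\times\Lambda\subseteq Z\times\Lambda$, and let $\F_0(\Lambda)$ consist of $G$-bundles on $\BB H\times\Lambda$.
The map in question is $\|\F\|\to\|\F_0\|$.
Since $\F_0$ is a colimit of manifolds, it suffices to show that $\F\times_{\F_0}\Lambda\to\Lambda$ is an equivalence on concordance spaces for each $P_0\in\F_0(\Lambda)$.

By Lemma \ref{local}(2), this fiber product is the classifying stack over $\Lambda$ of the sheaf of groups $\mathcal K$ of germs of automorphisms of the pullback of $P_0$ which extend the identity.
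The logarithm identifies $\mathcal K$ with the germs of sections of the adjoint bundle vanishing along $\BB H\times\Lambda$.
Scaling therefore contracts each fiber power of $\mathcal K$ onto $\Lambda$, and the claim follows on taking the bar construction.
Representability is a condition on $H\to G$, and selects corresponding components on the two sides.
\end{proof}

Let $\sM\subseteq\sD$ consist of the stacks $\RR^m\times\BB G$.
By the Yoneda lemma, every orbispace $X$ is the colimit of $\Pi Y$ over the $Y\in\sM$ equipped with a map $\Pi Y\to X$.
Define $\underline X$ to be the sheafification of
\begin{equation}\label{underline}
Z\mapsto\colim_{Y\in\sM_{/X}}\|\Map_\sD(Z\times-,Y)\|.
\end{equation}
A \emph{map from $Z$ to $X$} is a section of $\underline X$ over $Z$.

\begin{lemma}\label{constant}
The stalk of $\underline X$ at $z\in Z$ is $X(\BB G_z)$.
If $Z$ is smooth, then $\underline X(Z)\simeq\Map(\Pi Z,X)$.
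Sections of $\underline X$ over a closed substack extend uniquely to a germ of neighborhood, and $\underline X(Z\times\RR)\simeq\underline X(Z)$.
\end{lemma}

\begin{proof}
The first statement follows from Lemma \ref{stalk}.
The second is then an equivalence of sheaves which can be checked on slice charts.
Next, if $Z'\to Z$ is an isomorphism on isotropy groups, then the sheaf $\underline X$ on $|Z'|$ is pulled back from $|Z|$, as one sees on stalks.
The last two statements hold for the pullback of any sheaf on a paracompact space \cite[Corollary 7.1.5.6]{htt}, \cite[\S A.2]{ha}.
\end{proof}

\subsection{Virtual bundles}

Let $\Vect(\BB G)$ be the classifying space of the topological groupoid of real $G$-representations, and let $K$ be the group completion of the orbispace $\Vect$.
By Lemma \ref{stalk} for $\GL_n(\RR)$, the sheaf $\underline K$ is the sheafification of the group completed concordance space of vector bundles.
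Thus vector bundles have classes in $\underline K$.

We extend this to \emph{perfect complexes}, meaning complexes locally built from vector bundles by shifts and cones, as in \cite{ehksy,blakeykeenan}.
Suppose a stable category is generated by a retract closed additive subcategory whose mapping spectra are connective.
Then its $K$-theory space is the group completion of that subcategory \cite{fontes}, \cite[Corollary 8.1.3]{hebestreitsteimle}.
By Lemma \ref{local}(1), this applies to germs of vector bundles among germs of perfect complexes.
So the sheafified algebraic $K$-theory of perfect complexes is the sheafified group completion of vector bundles, and it maps to $\underline K$.
We obtain a natural class $[T]\in\underline K(Z)$ for each perfect complex $T$ on $Z$, and a natural path
\begin{equation}\label{additivity}
[T]\simeq[T']+[T'']
\end{equation}
for each fiber sequence $T'\to T\to T''$.
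By Lemma \ref{constant}, a family of perfect complexes on $Z\times\RR$ also gives a path, along which lifts to $B$ can be transported.

\subsection{Global charts}

Global charts do exist over a fixed $\BB G$.
The following is an equivariant and relative form of the embedding theorem in \cite{spivak}.
To \emph{stabilize} a chart is to multiply its domain by a representation $W'$ and to replace $(\tau,s)$ by $(\tau\oplus W',s\oplus\mathrm{id})$.

\begin{lemma}\label{chart}
Let $A$ be a representation of $G$, let $\pi:Z\to A/G$ be proper and representable, and let $C_0\subseteq C\subseteq A$ be compact and invariant.
Over a neighborhood of $C$, the stack $Z$ is the derived zero locus of a section of a vector bundle on an open subset of $(A\times W)/G$, for some representation $W$.
If such a chart is given near $C_0$, then the new one can be chosen isomorphic near $C_0$ to a stabilization of it.
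\end{lemma}

\begin{proof}
By Lemma \ref{local}, $Z$ is locally $(G\times_HZ(s_0))/G$ with $Z(s_0)\subseteq U_0$.
Embed each $G\times_HU_0$ in a representation, and combine finitely many of these embeddings with invariant cutoff functions.
Over a neighborhood of $C$ we obtain a map $j=(\pi,e):Z\to(A\times W)/G$ which is injective on points and on $H^0$ of tangent complexes, before dividing by $G$.
In the relative case, we take $e$ near $C_0$ to be the given map, with its other components zero.
The relative tangent complex of $j$ is $N[-1]$ for a vector bundle $N$ on $Z$.

Locally, $j$ is the inclusion of a derived zero locus.
To see this, use the equivariant implicit function theorem to arrange $ds_0=0$ at the given point.
Extend $j$ to the slice $U_0$ by Lemma \ref{local}(3).
The extension is an embedding near the point, and $Z$ is cut out by normal coordinates together with an extension of $s_0$.
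With a partition of unity, it follows that invariant functions extend from $Z$ to a neighborhood.
By compactness $N$ is a summand of a representation, so it is classified by a map to a Grassmannian.
This map extends to a neighborhood, and so $N$ extends to a bundle $\tau$.
In the relative case, the identification of $\tau$ with the given bundle along $Z$ also extends near $C_0$.

Consider pairs consisting of a local section $s$ of $\tau$ and a null homotopy of its restriction to $Z$.
They form a sheaf of modules over the invariant smooth functions.
Such a pair determines a map $Z\to Z(s)$ and a derivative $ds:N\to\tau|_Z=N$, which depends linearly on the pair.
By the local description of $j$, each point of $Z$ has a neighborhood carrying a pair whose derivative is within $\frac12$ of the identity in a fixed operator norm.
Near $C_0$ we use the given pair.
A partition of unity produces a global pair with the same estimate.
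Then $Z\to Z(s)$ is injective and induces an equivalence on tangent complexes.
It is therefore an open embedding, and we finish by shrinking the neighborhood.
\end{proof}

\section{Thom spectra}

\subsection{Prespectra}

We need a smooth form of the prespectrum model of \cite{lnp}.
We model the Thom space of a vector bundle $\tau$ by the quotient sheaf $\tau/(\tau-0)$.
A section of this sheaf is a closed set $C$, called the \emph{support}, together with a germ along $C$ of a map to $\tau$ which meets the zero section exactly along $C$.

Let $V$ and $V'$ be Euclidean vector bundles on a smooth stack $Y$.
Let $\mathbb O(V,V')$ be the pointed set of sections of the Thom space of $V'-\iota V$ over the bundle of isometric embeddings $\iota:V\to V'$.
We write its elements as $(\iota,w)$, and compose them as affine maps $v\mapsto\iota v+w$.

Fix an orbispace $X$.
A \emph{prespectrum over $X$} consists of a pointed functor $V\mapsto\F(Y,V)$ from this category to pointed spaces for each smooth $Y$ over $X$, together with coherent pullbacks along representable maps over $X$.
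An object $E\in\Sp(X)$ gives the prespectrum
\[
\cU E(Y,V):=\Omega^\infty\hom(Y^{-V},E),
\]
and $\cU$ has a left adjoint $\cL$.
Given $\BB G\to X$ and a representation $V$, let $\F_G(V)$ be the pointed $G$-space with $H$-fixed points $\|\F(\BB H\times-,V)\|$.
These spaces form a $G$-prespectrum.

\begin{lemma}\label{spectrify}
The natural map $\colim_V\Sigma^{-V}\Sigma^\infty\F_G(V)\to(\cL\F)|_{\BB G}$ is an equivalence.
In particular, $\cL\cU\simeq\mathrm{id}$, and $\cL$ inverts any map which induces isomorphisms on all the groups $\pi_k(\F_G(V)^G)$.
\end{lemma}

\begin{proof}
Both sides preserve colimits in $\F$, so we may take $\F$ to be freely generated at some $(Y_0,V_0)$.
Then $\cL\F=Y_0^{-V_0}$, and its restriction to $\BB G$ is the Thom spectrum of $-V_0$ over the $G$-space $P:=\BB G\times_X\Pi Y_0$.
On the other side, $\F_G(V)$ is the Thom space of $V-\iota V_0$ over the bundle on $P$ of embeddings $\iota:V_0\to V$.
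These spaces of embeddings become equivariantly contractible as $V$ exhausts a complete universe.
This proves the first assertion.
The others are the corresponding standard facts about $G$-prespectra \cite[I.4]{lms}.
\end{proof}

\subsection{Thom spectra of tangential structures}

Let $B$ be an orbispace with maps to $X$ and $\beta:B\to K$.
A section of the prespectrum $\cT_B$ over $(Y,V)$ is a closed set $C\subseteq Y$ with a germ along $C$ of the following data:
\begin{itemize}
\item a vector bundle $\tau$ and a linear map $\phi:V\to\tau$;
\item a section $s$ of $\tau$ with zero set $C$;
\item a map $b$ to $B$ lifting both the map to $X$ and the class of the complex $[V\xrightarrow\phi\tau]$.
\end{itemize}
A morphism $(\iota,w)$ with $V'=V\oplus N$ replaces $(\tau,\phi,s)$ by $(\tau\oplus N,\phi\oplus1,s\oplus w)$, which leaves the complex unchanged.
Put $\Th_XB:=\cL\cT_B$ and $\Th B:=\Th_\N B$.

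Over $\BB G$, let $B_V$ be the pullback of $B$ along $\Vect\to K$, $\tau\mapsto V-\tau$.
The map $\phi$ is a convex choice, so $(\cT_B)_G(V)$ is the Thom space $B_V^\tau$.
By the group completion theorem, $\colim_VB_V\simeq B\times_X\BB G$.
Lemma \ref{spectrify} thus identifies the restriction of $\Th_XB$ to $\BB G$ with the classical equivariant Thom spectrum $\colim_V\Sigma^{-V}B_V^\tau$ of $-\beta$.
(Brink and Lenz \cite{brinklenz} compare constructions of this kind with colimits of the $J$-homomorphism; we will not need this.)
In each of the following statements there is an evident map of prespectra, which is an equivalence by this description.

\begin{enumerate}
\item[(T1)] $\Th_XB$ commutes with base change in $X$, and $f_!\Th_XB\simeq\Th_{X'}B$ for $f:X\to X'$.
\item[(T2)] $\Th_X(X,0)\simeq\1$. For a vector bundle $\xi$ on $X$, level $V\oplus\xi$ for the structure $\xi+\beta$ agrees with level $V$ for $\beta$, so $\Th_X(B,\xi+\beta)\simeq S^{-\xi}\wedge\Th_X(B,\beta)$.
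\item[(T3)] Schwede's $\SSS(V)$, $\mO(V)$ and $\MO(V)$ are the Thom spaces of the tautological bundles $\tau$ over a point, $\mathrm{Gr}_{|V|}(V\oplus\RR^\infty)$ and $\mathrm{Gr}_{|V|}(V\oplus V)$ \cite[\S6.1]{schwede}. Under $\tau\mapsto V-\tau$, these Grassmannians have colimits $\N$, $\bO$ and $K_0$ \cite[\S2.4]{schwede}. Taking $\phi$ to be orthogonal projection from the first summand identifies the associated orbispectra with $\Th\N$, $\Th\bO$ and $\Th K_0$.
\end{enumerate}

In particular, for a tangential structure $B$ and a vector bundle $\xi$ on $X$,
\begin{equation}\label{twist}
\Th(X\times_\N B,\xi+\beta)\simeq X^{-\xi}\wedge\Th B.
\end{equation}
For a smooth stack $X$ we define $S^{TX}:=\Th_X(X,-[TX])$.
It is invertible, since it is so over each $\BB G$, and we denote its inverse by $S^{-TX}$.

\subsection{Cocycles}

Let $\cZ_B(Y,V)$ be the space of germs, along the zero section, of proper representable maps from derived stacks $Z$ to neighborhoods of the zero section of $V$.
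These are equipped with a map $Z\to B$ lifting the map to $X$ and the class $[T_{Z/Y}]$.
We call them \emph{cocycles}.
The base point is the empty cocycle, and the support is the image of the fiber over the zero section.
Cocycles pull back in $Y$ by derived fiber product.
A morphism $(\iota,w)$ acts by composing with $v\mapsto\iota v+w$, which does not change $T_{Z/Y}$.
So $\cZ_B$ is a prespectrum, and it is a sheaf in $Y$.

For representations $A$ and $V$ of $G$ and a map $\BB G\to X$, write $\cZ_B[A,V]$ for the set of compactly supported sections over $(A/G,V)$, modulo compactly supported concordance.
Define $\cT_B[A,V]$ in the same way.

\begin{proposition}\label{equivariant}
There is a natural map of prespectra $c:\cZ_B\to\cU(\Th_XB)$ which induces bijections
\[
\cZ_B[A,V]\to[S^A,S^V\wedge\Th_XB]^G.
\]
On a cocycle presented by a global chart, $c$ is the associated collapse map.
\end{proposition}

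\begin{proof}
For a Euclidean bundle $W$ on $Y$, consider the sections of $\cT_B$ over the total space of $W$, at level $V\oplus W$, whose support is proper over $Y$.
An isometric embedding $W\subseteq W\oplus N$ acts on these by pulling back and applying the tautological section of $N$; this is stabilization.
Let $\cQ(Y,V)$ be their colimit over the category of Euclidean bundles $W$ and isometric embeddings.
We construct maps
\begin{equation}\label{zigzag}
\cU(\Th_XB)\longleftarrow\cQ\longrightarrow\cZ_B.
\end{equation}
The left map is the unit $\cT_B\to\cU(\Th_XB)$, followed by the inverse of the equivalence $\cU E(V)\to\Omega^W\cU E(V\oplus W)$.

The right map sends $(\tau,\phi,s,b)$ to the derived zero locus
\[
Z=\{(y,w,v):\phi(v,0)=s(y,w)\},
\]
mapped to $V$ by $(y,v)$.
This is unchanged by stabilization and commutes with the action of $\mathbb O$.
Its tangent complex over $Y$ has the form $[V\oplus W\to\tau]$.
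After the sign change $w\mapsto-w$, its differential and $\phi$ are both the identity on any summand added by stabilization or by $\mathbb O$.
The straight line between these two differentials is therefore natural in all the data.
We use it to transport $b$ to a lift of $[T_{Z/Y}]$.

Put $\cQ[A,V]:=\colim_W\cT_B[A\oplus W,V\oplus W]$, with $W$ running over representations.
We claim that both maps in \eqref{zigzag} are bijective on these sets.

\emph{The left map.}
It suffices to show that $\cT_B[A',V']=[S^{A'},B_{V'}^\tau]^G$ for all $A'$ and $V'$.
A based $G$-map to this Thom space is determined up to homotopy by its germ along the inverse image of the zero section.
This germ consists of a $G$-map from an open set $O\subseteq A'$ to $B_{V'}$ and a section of $\tau$ with compact zero set, which we may take to be smooth.
By Lemma \ref{constant}, maps $O\to B_{V'}$ are up to homotopy the same as pairs $(\tau,b)$.
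The same argument applies to homotopies.

\emph{The right map.}
Let $Z$ be a cocycle, let $\pi_V$ be its map to $V$, and let $Z_0:=\pi_V^{-1}(0)$ be the derived fiber.
The derived zero locus $\{(z,v,\lambda):\pi_V(z)=\lambda v\}$, mapped to $V$ by $v$, is a concordance from $Z$ to $Z_0\times V$.
By Lemma \ref{constant}, lifts to $B$ on a germ are the same as lifts on its fiber over the zero section, so the lift extends over this concordance.
Thus $\cZ_B[A,V]$ is the set of concordance classes of compact $Z_0\to A/G$ with a lift of $[T_{Z_0/(A/G)}]+[V]$.
On the other side, we may scale $\phi|_V$ to zero, and then our map sends $(W,\tau,s,b)$ to $(Z(s),b)$.

By Lemma \ref{chart}, every $Z_0$ has the form $Z(s)$.
Its lift extends to a neighborhood by Lemma \ref{constant}, which proves surjectivity.
For injectivity, take a concordance between two zero loci, constant near its ends.
Apply the relative part of Lemma \ref{chart} over $A\times\RR$, and extend the lift relative to the ends.
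This gives a concordance between stabilizations of the two charts, and proves the claim.

On concordance spaces, the colimit defining $\cQ$ becomes a colimit over the topological category of representations and embeddings, which is filtered.
By \eqref{bbp}, the claim for $A=\RR^k$ therefore says that both maps in \eqref{zigzag} satisfy the hypothesis of Lemma \ref{spectrify}.
So $\cL\cZ_B\simeq\cL\cQ\simeq\Th_XB$, and we define $c$ to be the unit of the adjunction.
Its composite with $\cQ\to\cZ_B$ is the left map of \eqref{zigzag}.
This is the assertion about collapse maps, and the claim now gives the bijections.
\end{proof}

\section{Bordism of derived stacks}

\subsection{Definitions}

Let $B$ be a tangential structure and let $\fX$ be a sheaf on $\sD$.
Let $\Bord^n(B;\fX)$ be the following pointed sheaf on manifolds.
A section over $\Lambda$ is a germ along $\Lambda\times0$ of a derived stack $Z$ which is proper over a neighborhood of $\Lambda\times0$ in $\Lambda\times\RR^n$.
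It is equipped with a lift of $[T_{Z/\Lambda}]$ to $B$ and a section of $\fX$.
The map to $\Lambda\times\RR^n$ need not be representable.

A function on $\Lambda$ supplies an extra coordinate on $Z$.
This gives structure maps which make the spaces $\|\Bord^n(B;\fX)\|$ into a sequential prespectrum.
We denote the associated spectrum by $\Bord(B;\fX)$, and put $\Bord(B):=\Bord(B;*)$.

Its homotopy groups are bordism groups.
Indeed, by \eqref{bbp} a class in $\pi_{n+k}\|\Bord^n(B;\fX)\|$ is a compactly supported section over $\RR^{n+k}$.
As in the proof of Proposition \ref{equivariant}, it is determined by its fiber $Z_0$ over $0\in\RR^n$.
This is a compact derived stack with a lift of $[TZ_0]-[\RR^k]$, a section of $\fX$, and a map to $\RR^{n+k}$ which can be scaled to zero.
In particular $\pi_k\Bord(B)=\Omega_k(B)$.
We also see that $\Bord(B;-)$ inverts smooth homotopy equivalences of sheaves, since a homotopy gives a bordism $Z_0\times\RR$.

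\subsection{Locality}

\begin{proposition}\label{locality}
The functor $\fX\mapsto\Bord(B;\fX)$ preserves colimits of sheaves on $\sD$.
\end{proposition}

\begin{proof}
Let $\Psi^n(\fX)\subseteq\Bord^n(B;\fX)$ be the subsheaf on which $|Z|\to\Lambda\times\RR^n$ is injective, hence a closed embedding into its target neighborhood.
These subsheaves are preserved by the structure maps.
We claim that they define the same spectrum.

Let $\pi:Z\to\RR^{n+k}\times\RR^n$ be a compactly supported section.
Using invariant polynomials on slice charts and cutoff functions, choose a map $e:Z\to\RR^m$ which is injective on the coarse space near the compact fiber $Z_0$.
Consider the family of maps
\[
Z\times\RR^m\to(\RR^{n+k}\times\RR^m)\times(\RR^n\times\RR^m),\qquad(z,u)\mapsto\bigl(\pi_1(z),u+te(z);\ \pi_2(z),u\bigr),
\]
with the lift to $B$ transported in $t$.
It is a compactly supported concordance.
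At $t=0$ it is the $m$-fold suspension of $Z$, and at $t=1$ it is injective on coarse spaces.
So the map from the spectrum defined by $\Psi$ is surjective on homotopy groups.
If $\pi$ is already injective on coarse spaces, then so is the displayed map for every $t$.
Applying the same construction to a concordance between sections of $\Psi^n(\fX)$ therefore proves injectivity.

Now compute the stalk of $\Psi^n(\fX)$ at $\lambda\in\Lambda$.
A germ is either empty or has exactly one point $z$ over $(\lambda,0)$.
In the second case, the inverse images of neighborhoods of $(\lambda,0)$ form a neighborhood basis of $z$.
The stalk is thus
\[
\Psi^n(\fX)_\lambda\simeq{*}\sqcup\colim_{(Z,z)}\fX_z.
\]
Here $\fX_z$ is the stalk of $\fX$, and the colimit is over the $\infty$-groupoid of pointed germs of derived stacks with an embedding of the coarse space and a lift to $B$.
This indexing groupoid does not depend on $\fX$.
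Stalks preserve colimits and detect equivalences, so $\Psi^n$ is a colimit preserving functor to pointed sheaves.
Passing to concordance spaces and then to spectra also preserves colimits.
\end{proof}

\begin{corollary}\label{assembly}
The forgetful map $\colim_{Y'\in\sM}\Bord(B;Y')\to\Bord(B)$ is an equivalence.
\end{corollary}

\begin{proof}
For each $n$, the map from $Y'$ to the sheaf $\Map_\sD(-\times\mathbf A^n,Y')$ is a smooth homotopy equivalence.
Take the colimit over $[n]$ and $Y'$ and apply Proposition \ref{locality}.
By \eqref{underline}, the source of the forgetful map becomes $\Bord(B;\underline\N)$.
The sheaf $\underline\N$ has contractible stalks, so it is terminal.
\end{proof}

\subsection{Pontryagin--Thom isomorphism}

\begin{proof}[Proof of Theorem \ref{pt}]
Since $\1$ is the colimit of the suspension spectra of the stacks $Y'\in\sM$, we have
\[
\textstyle\int\Th B\simeq\colim\limits_{Y'\in\sM}\hom(DY',\Th B).
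\]
By Corollary \ref{assembly}, it suffices to construct an equivalence
\begin{equation}\label{goal}
\Bord(B;Y')\to\hom(DY',\Th B)
\end{equation}
which is natural in $Y'\in\sM$ and in $B$.

\emph{A geometric model for the dual.}
Regard $\Delta:\N\to\N\times\N$ as a structure over $X=\N\times\N$, with $\beta=0$.
Its Thom spectrum is $\Delta_!\1$ by (T1) and (T2).
Define a prespectrum over $\N$ by
\[
\cD_{Y'}(Y,V):=\cZ_\Delta(Y\times Y',V).
\]
Its sections are cocycles $P$ over $Y\times Y'$ which are representable over both $Y$ and $Y'$, with a path $[T_{P/Y\times Y'}]\simeq0$.
By \eqref{Ddef}, $\cU(\Delta_!\1)(Y\times Y',V)=\cU(DY')(Y,V)$.
Proposition \ref{equivariant}, applied to products of groups, shows that $c:\cD_{Y'}\to\cU(DY')$ satisfies the hypothesis of Lemma \ref{spectrify}.
Hence $\cL\cD_{Y'}\simeq DY'$, naturally in $Y'$.

\emph{The pairing.}
Given $Z\in\Bord^n(B;Y')(\Lambda)$ and $P\in\cD_{Y'}(Y,V)$, form the derived fiber product $Z':=P\times_{Y'}Z$.
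It is proper over a neighborhood of the zero section in $\Lambda\times\RR^n\times V$.
It is representable over $Z$ because $P\to Y'$ is representable.
It is representable over $Y$ because $Z\to Y'$ and $P\to Y$ are.
There is a natural fiber sequence on $Z'$,
\[
T_{P/Y\times Y'}\to T_{Z'/Y\times\Lambda}\to T_{Z/\Lambda}.
\]
By \eqref{additivity} and the framing of $P$, the lift on $Z$ pulls back to a lift of $[T_{Z'/Y\times\Lambda}]$.
We obtain a pairing
\[
\Bord^n(B;Y')(\Lambda)\wedge\cD_{Y'}(Y,V)\to\cZ_B(Y\times\Lambda,\RR^n\oplus V).
\]
It commutes with pullback in $Y$ and $\Lambda$, and with the structure maps in $V$ and $\RR^n$, since the latter change none of the tangent complexes.
For a map $Y'\to Y''$, pushing forward $Z$ corresponds to pulling back $P$.

Compose this pairing with $c$.
The result takes values in $\cU(\Sigma^n\Th B)(Y\times\Lambda,V)$, which is homotopy invariant in $\Lambda$.
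By adjunction we obtain maps
\[
\|\Bord^n(B;Y')\|\to\Map\bigl(\cD_{Y'},\cU(\Sigma^n\Th B)\bigr)\simeq\Map(DY',\Sigma^n\Th B),
\]
compatible with the structure maps in $n$.
They define the natural map \eqref{goal}.

\emph{Evaluation on the diagonal.}
Both sides of \eqref{goal} are homotopy invariant in $Y'$, so take $Y'=\BB G$.
The equivalence $\BB G^\g\simeq D(\BB G)$ is induced by the collapse map $\theta_0$ of \eqref{theta}, which comes from an embedding of the orbit $G=(G\times G)/G$.
By Proposition \ref{equivariant}, it is $c(P)$ for the compactly supported cocycle
\[
P=\BB G\xrightarrow{(0,\mathrm{id})}\g/G\times\BB G
\]
with a suitable framing.
The relative tangent class of $P$ is $-[T(\g/G)]$, so the framing is a trivialization of $[T(\g/G)]$ along $\BB G$.
It extends over $\g/G$ by homotopy invariance.

For this $P$ we have $P\times_{\BB G}Z=Z$.
Thus on $\pi_k$, for $n$ large, the map \eqref{goal} is the composite
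\[
\pi_{n+k}\|\Bord^n(B;\BB G)\|\to\cZ_B[\g\oplus\RR^{n+k},\RR^n]\xrightarrow c[S^{\g\oplus\RR^k},\Th B]^G.
\]
The first map regards $Z\to\BB G$ as mapping to $0\in\g/G$, and uses the trivialization to convert the lift.
It is a bijection: the inverse forgets the map to $\g$, which can be scaled to zero by a compactly supported concordance.
The second map is a bijection by Proposition \ref{equivariant}.
So \eqref{goal} is an equivalence.

The three displayed isomorphisms of the theorem follow from (T3) and \eqref{twist}, taking cofibers for pairs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maps}]
By Theorem \ref{duality}(2) and \eqref{twist}, the mapping spectrum is
$\int X^{-\xi}\wedge Y^{-\zeta}\simeq\int\Th(X\times_\N Y,\xi+\zeta)$.
Apply Theorem \ref{pt}.
\end{proof}

\section{Smooth stacks}

\subsection{Atiyah duality}

\begin{proposition}\label{atiyah}
Let $X$ be a smooth stack without boundary, and let $\xi$ be a vector bundle on $X$.
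There is an equivalence
\begin{equation}\label{atiyahmap}
O^{\xi-TX}\to\colim_{C\subseteq O\text{ compact}}D\bigl((X,X-C)^{-\xi}\bigr),
\end{equation}
natural in the open substack $O\subseteq X$.
\end{proposition}

\begin{proof}
The diagonal of $X$ is proper and representable, with relative tangent class $-[TX]$.
It is therefore a cocycle over $X\times X$ for the structure $(X,-[TX])$.
By (T1), its image under $c$ is a map $\1\to\Delta_!S^{TX}$ in $\Sp(X\times X)$.
Equivalently, we have a pairing
\[
S^{\xi-TX}\boxtimes S^{-\xi}\to\Delta_!\1.
\]
The cocycle is empty over $O'\times(X-C)$ whenever $O'\subseteq C$, so the pairing has a canonical null homotopy there.
Pushing forward to $\N\times\N$ gives a map $(O')^{\xi-TX}\to D((X,X-C)^{-\xi})$.
We define \eqref{atiyahmap} as its colimit over all $O'\subseteq C\subseteq O$ with $O'$ open and $C$ compact.

Call $O$ \emph{good} if \eqref{atiyahmap} is an equivalence.
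Both sides preserve directed unions.
Both also satisfy Mayer--Vietoris; on the right this follows from the open cover $X-(C_1\cap C_2)=(X-C_1)\cup(X-C_2)$.
So it suffices to show that every open substack of a slice chart $V/G$ is good.

First let $O$ be the quotient of a nonempty invariant convex open subset of $V$.
Then $O\simeq\BB G$, and $(X,X-C)\simeq\BB G^V$ for a cofinal family of $C$.
The pairing is given by the cocycle $\BB G\to\BB G\times V/G$.
A chart for this cocycle is a tubular neighborhood of the orbit $G$ in the product of $V$ with a representation of $G\times G$.
By Proposition \ref{equivariant}, the pairing is the collapse map $\theta_{V-\xi}$ of \eqref{theta}, up to an equivalence in its first variable.
This pairing is universal, so $O$ is good.
Invariant convex open sets are closed under finite intersections, so any union of them is good.

Now let $O\subseteq V$ be any invariant open set, and let $O_1$ be the union of the invariant convex open sets inside it.
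Then $O=O_1\cup(O-V^G)$.
The sets $O-V^G$ and $O_1-V^G$ are covered by slice charts of proper closed subgroups.
Closed subgroups of $G$ satisfy the descending chain condition, so by induction these two sets are good.
Hence $O$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{duality}(3)]
Apply Proposition \ref{atiyah} to the interior of $X$.
Taking $O$ to be the whole interior gives $X^{\xi-TX}\simeq D((X,\partial X)^{-\xi})$.
Taking $O$ to be the open collar on $\partial X-A$ gives
\[
(\partial X-A^\circ)^{\xi-TX}\simeq D((X,X-O)^{-\xi}).
\]
The cofiber of the map between the left sides is $(X,\partial X-A^\circ)^{\xi-TX}$.
The cofiber of the map between the right sides is the dual of $(X-O,\partial X)^{-\xi}$, which is $(X,A)^{-\xi}$ by excision.
Naturality in $O$ says that inclusions and collapse maps are dual to each other.
\end{proof}

\subsection{Bordism of smooth stacks}

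\begin{proof}[Proof of Proposition \ref{smoothfails}]
Let $\mathcal P$ be the family of proper subgroups of $G$, and consider the pair $(\BB G,E\mathcal P/G)$.
Its smooth bordism groups are those of compact $G$-manifolds $U$ with no fixed points on the boundary, graded by $\dim U-\dim G$.
The point is nonzero in degree $-\dim G$, since the parity of the number of fixed points of a zero-dimensional $G$-manifold is a bordism invariant.

By Theorem \ref{duality}, the $\mO$-homology of the same pair is
\[
\pi_*^G\bigl(S^{-\g}\wedge\tilde E\mathcal P\wedge\mO\bigr)=\pi_*\bigl(S^{-\g^G}\wedge\Phi^G\mO\bigr).
\]
An invariant subspace $\tau\subseteq V\oplus\RR^\infty$ of dimension $|V|$ satisfies $\dim\tau^G\geq\dim V^G$.
Hence $\Phi^G\mO$ is connective, and these groups vanish in degrees below $-\dim\g^G$.
If the identity component of $G$ is not central, then $\dim\g^G<\dim G$.
The two theories therefore differ in degree $-\dim G$.
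\end{proof}

\end{document}
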